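\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,dsfont}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\1}{\mathds{1}}
\newcommand{\s}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bim}{\text{-}\mathrm{Bim}}
\newcommand{\mm}{\mathfrak{m}}
\renewcommand{\Vec}{\mathrm{Vec}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{#1.}\itshape\ }{\par\medskip}

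\title{Fusion Categories Acting on Division Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An action of a fusion category on a division algebra $D$ is a tensor functor to the category of $D$-bimodules. Over an algebraically closed field of characteristic zero, we show that the intertwiners of an inner faithful action all come from an ordinary Galois extension of fields and a Tannakian subcategory of the Drinfeld center. It follows that every inner faithful action of a semisimple Hopf algebra on a division algebra is Hopf--Galois. We then prove that a fusion category, or a semisimple Hopf algebra, acts inner faithfully on a division algebra of finite degree if and only if it is group-theoretical. These results answer questions of Cuadra--Etingof and Etingof--Walton, and disprove a conjecture of Artamonov about quantum tori.
\end{abstract}

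\maketitle
\tableofcontents

\section{Introduction}

Galois theory rests on Artin's lemma: if a finite group $G$ acts faithfully on a field $L$, then $L/L^G$ is Galois of degree $|G|$. A division algebra $D$ can have finite symmetries that do not form a group, such as a grading or an action of a semisimple Hopf algebra $H$. All of these are instances of one categorical notion. An \emph{action} of a fusion category $\s C$ on $D$ is a tensor functor $\Phi$ from $\s C$ to $D$-bimodules, and it is \emph{inner faithful} if it does not factor through a proper quotient of $\s C$. When $\s C$ is the category of $H$-comodules, this recovers the usual condition that no nonzero Hopf ideal annihilates $D$.

We work over an algebraically closed field $\kk$ of characteristic zero. Etingof and Walton \cite{EW1} proved that the only semisimple Hopf algebras acting inner faithfully on a field are group algebras. This paper has two goals. The first is to extend Artin's lemma to semisimple Hopf actions on arbitrary division algebras. The second is to determine exactly which fusion categories and semisimple Hopf algebras act on a \emph{central} division algebra, meaning one of finite dimension over its center.

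We draw on two lines of research. One is the study of Hopf actions on noncommutative domains \cite{BCF,CFM,SVO,EW1,CEW,EW2,CE,EN}. The other is the theory of fusion categories over fields that are not algebraically closed. Sanford and Snyder \cite{SS} showed that every invertible fusion category over a field $K$ is Morita equivalent to a Galois-twisted category $\Vec_L^\omega(\Gal(L/K))$, and that the Morita trivial ones among these are the bimodule categories of normal division algebras. The two subjects meet because the image of an action $\Phi$ is linear over a large subfield $K$ of the center of $D$, and is usually not split over $K$.

Our main construction is a commutative algebra $R_\Phi$ in the ind-completion of the Drinfeld center $\s Z(\s C)$. It records all bimodule maps between the objects $\Phi X$. We show that it is a Galois twist of an algebra defined over $\kk$, and that inner faithfulness leaves only one possibility for it.

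\begin{restated}{Theorem \ref{Thm:Structure}}
Let $\Phi$ be an inner faithful action of a fusion category $\s C$ on a division algebra $D$. There are a finite Galois extension $L/K$ with group $G$ and a fully faithful braided tensor functor $T:\Rep(G)\to\s Z(\s C)$ such that $R_\Phi\cong T(L)$.
\end{restated}

For Hopf algebras this gives the analogue of Artin's lemma, with no finiteness assumption on $D$.

\begin{restated}{Theorem \ref{Thm:Artin}}
If a semisimple Hopf algebra $H$ acts inner faithfully on a division algebra $D$, then $D\#H$ is simple, $[D:D^H]=\dim H$, and $D/D^H$ is Hopf--Galois.
\end{restated}

The inequality $[D:D^H]\leq\dim H$ is due to Bergen, Cohen and Fischman \cite{BCF}, and the three conclusions are equivalent to each other by \cite{CFM}. What is new is that they always hold. As a consequence, $A\#H$ is prime for every inner faithful action on an Ore domain $A$. This condition appears as a hypothesis in noncommutative invariant theory, for example in \cite{KWZ}.

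When $D$ is central, the subcategory $\Rep(G)$ turns out to be Lagrangian. Together with two existence results, this gives a classification.

\begin{restated}{Theorems \ref{Thm:Categories} and \ref{Thm:Hopf}}
A fusion category acts inner faithfully on some central division algebra if and only if it is group-theoretical. A semisimple Hopf algebra acts inner faithfully on some central division algebra, or equivalently on some PI domain, if and only if it is group-theoretical.
\end{restated}

Cuadra and Etingof \cite{CE} asked whether every finite dimensional Hopf algebra acts inner faithfully on a central division algebra. They constructed actions of certain twisted group algebras, and Etingof and Negron \cite{EN} did the same for many pointed Hopf algebras. Since Nikshych \cite{Nik} found semisimple Hopf algebras that are not group-theoretical, the answer is no, already in dimension $36$.

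We give two further applications. Etingof and Walton \cite[\S5]{EW1} asked whether an inner faithful action of a semisimple $H$ on a domain of PI degree $d$ forces the simple $H^*$-modules to have dimension at most $d^2$. This was proved in \cite{CE} for Hopf--Galois actions. Corollary \ref{Cor:Degree} shows that these dimensions always divide $d^2$. Next, Artamonov conjectured that every finite dimensional Hopf algebra acts inner faithfully on the division ring of fractions of some quantum torus (see \cite{Art} and the introduction of \cite{EN}). Reduction modulo primes shows that this is false.

\begin{restated}{Corollary \ref{Cor:Tori}}
A semisimple Hopf algebra is group-theoretical if it acts inner faithfully on the enveloping algebra of a finite dimensional Lie algebra, or on the division ring of fractions of a quantum torus or of a Weyl algebra.
\end{restated}

Several ingredients are borrowed. The algebra $R_\Phi$ is the central algebra that Brugui\`eres and Natale \cite{BN} attach to a tensor functor. The use of rigidity follows \cite{EW1}, where it enters through the finiteness of the set of coideal subalgebras. Lemma \ref{Lem:Section} adapts an extremal argument of Skryabin \cite{Skr}, and Lemma \ref{Lem:Generic} is in the spirit of Merkurjev's index formula \cite{Mer}. Reduction modulo primes was introduced into this subject in \cite{CEW,EW2}. We do not classify the non-semisimple Hopf algebras that act on central division algebras.

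Section \ref{Sec:Prelim} collects background on \'etale algebras, group-theoretical categories and actions. In Section \ref{Sec:Intertwiners} we construct $R_\Phi$ and show that it is \'etale over $K$. In Section \ref{Sec:Splitting} we split it by a Galois extension and prove Theorems \ref{Thm:Structure} and \ref{Thm:Artin}. Section \ref{Sec:Central} contains the classification for central division algebras, and Section \ref{Sec:Reduction} treats algebras that become PI modulo primes.

\section{Preliminaries}\label{Sec:Prelim}

Unless we say otherwise, algebras, categories and functors are $\kk$-linear, and the left and right actions of $\kk$ on a bimodule agree.

\subsection{Fusion categories and \'etale algebras}

Our general reference is \cite{EGNO}. We write $\dim X$ and $\dim\s C$ for Frobenius--Perron dimensions. The ind-completion $\widehat{\s C}$ consists of sums $\bigoplus_X X\otimes V_X$, where $X$ runs over the simple objects and the $V_X$ are arbitrary vector spaces. Such an object is \emph{finite} if it lies in $\s C$. Taking the $V_X$ to be finite dimensional over a field $K\supseteq\kk$ gives the split fusion category $\s C_K$ over $K$. An object of $\widehat{\s C}$ with a half-braiding is the same thing as an object of $\widehat{\s Z(\s C)}$.

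If $\s C$ is integral, its regular object $\Reg=\bigoplus_X X^{\oplus\dim X}$ is self-dual, has dimension $\dim \s C$, and satisfies
\begin{equation}\label{Eqn:Reg}
Y\otimes\Reg\cong\Reg^{\oplus\dim Y}\qquad\text{for all }Y\in\s C.
\end{equation}
In this case $\s C$ and $\s Z(\s C)$ have spherical structures whose dimensions are the Frobenius--Perron dimensions \cite[Props 8.23 and 8.24]{ENO1}.

We sometimes write morphisms built from the multiplication of an algebra as formulas in elements. Every such formula below stands for a planar string diagram.

\begin{definition}
An algebra $B$ is \emph{separable} if there is a morphism $e=e'\otimes e'':\1\to B\otimes B$ with $ae'\otimes e''=e'\otimes e''a$ and $e'e''=1$. It is \emph{connected} if $\Hom(\1,B)$ is one dimensional. An algebra in a braided category is \emph{\'etale} if it is commutative and separable.
\end{definition}

The next lemma is known. Part (i) is a form of Ocneanu rigidity, and the rest is Galois theory as in \cite{CHR,Kir}. We include the short proofs.

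\begin{lemma}\label{Lem:Etale}
Let $\s B$ be a braided fusion category, let $B\in\s B$ be a connected \'etale algebra, and let $\Omega\supseteq\kk$ be algebraically closed.
\begin{enumerate}[(i)]
\item Every connected \'etale algebra in $\s B_\Omega$ is the base extension of one in $\s B$.
\item The group $\Aut(B)$ is finite and equals $\Aut(B\otimes\Omega)$.
\item For any subgroup $G\leq\Aut(B)$, the algebra $B^G$ is connected \'etale.
\item If $B^G=\1$, then $T(V)=(B\otimes V)^G$ is a fully faithful braided tensor functor $\Rep(G)\to\s B$, and $\dim B=|G|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The underlying object comes from an object of $\s B$. The associative multiplications on that object form an affine scheme of finite type over $\kk$, acted on by the automorphism group of the object. At a given multiplication, the tangent space of the scheme consists of the Hochschild $2$-cocycles, and that of the orbit consists of the coboundaries. These agree for a separable algebra, so its orbit is open. A nonempty open subset of the base change to $\Omega$ contains a $\kk$-point. The existence of a unit and of $e$ are linear conditions, so they descend to $\kk$.

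(ii) For an automorphism $g$, the morphism $c=g(e')e''$ is a scalar, and it satisfies $g(a)c=ca$. Hence $c=0$ unless $g=1$, and so
\begin{equation}\label{Eqn:Orth}
g(e')h(e'')=\delta_{g,h}\qquad\text{for all }g,h\in\Aut(B).
\end{equation}
In particular, distinct automorphisms are linearly independent. The same holds over $\Omega$. Thus the automorphism scheme is finite, and all its points are defined over $\kk$.

(iii) By \eqref{Eqn:Orth}, the morphism $|G|^{-1}\sum_{g,h}g(e')\otimes h(e'')$ witnesses separability.

(iv) We claim that multiplication $T(V)\otimes B\to B\otimes V$ is invertible. It is enough to check this for the regular representation. There $T(V)\cong B$, and the map is
\[\kappa(a\otimes b)=\big(g(a)b\big)_{g\in G}.\]
Put $\kappa'\big((c_g)_g\big)=\sum_g g^{-1}(e')\otimes e''c_g$. Then $\kappa\kappa'=1$ by \eqref{Eqn:Orth}, while
\[\kappa'\kappa(a\otimes b)=\sum_g g^{-1}(e')\otimes e''g(a)b=\sum_g a\,g^{-1}(e')\otimes e''b.\]
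The morphism $\sum_g g^{-1}(e')\otimes e''$ lands in $B^G\otimes B=\1\otimes B$, so it equals $1\otimes 1$ by \eqref{Eqn:Orth}. This proves the claim, which also gives $\dim B=|G|$.

By the claim, the multiplication map $T(V)\otimes T(W)\to T(V\otimes W)$ becomes invertible after tensoring with $B$, so it is invertible. It respects the braidings because $B$ is commutative. Finally, $\Hom(\1,T(V))=V^G$, so $T$ is fully faithful by rigidity.
\end{proof}

\subsection{Group-theoretical categories}\label{Sec:GT}

A fusion category is \emph{group-theoretical} if it is Morita equivalent to some $\Vec_G^\omega$. It is then the category $\s C(G,\omega,F,\psi)$ of bimodules over a twisted group algebra $A=\kk^\psi[F]$ in $\Vec_G^\omega$, for a subgroup $F\leq G$. Its simple objects have dimensions $[F:F\cap gFg^{-1}]\dim\pi$, where $\pi$ is an irreducible projective representation of $F\cap gFg^{-1}$ \cite{Ost}. All of these numbers divide $|F|$.

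The functor $Y\mapsto A\otimes Y$ is a braided equivalence from $\s Z(\Vec_G^\omega)$ to the center of $\s C=\s C(G,\omega,F,\psi)$ \cite{Sch}. It carries the standard copy of $\Rep(G)$ to a subcategory of $\s Z(\s C)$, on which
\begin{equation}\label{Eqn:FixedF}
\Hom_{\s C}(\1,V)=V^F.
\end{equation}

\begin{theorem}[{\cite[\S4]{DGNO}, \cite[Thm 1.1]{ENO2}}]\label{Thm:DGNO}
Suppose that $\s Z(\s C)$ contains $\Rep(G)$ as a full braided subcategory, with $|G|=\dim\s C$. Then $\s C\simeq\s C(G,\omega,F,\psi)$ for some $\omega$, $F$ and $\psi$, in a way that identifies the given subcategory with the standard one.
\end{theorem}

A semisimple Hopf algebra $H$ is called group-theoretical if $\Rep(H)$ is. This is equivalent to the same condition on the category of $H$-comodules, since the two categories are Morita equivalent.

\begin{example}
For every odd prime $p$ there is a semisimple Hopf algebra of dimension $4p^2$ which is not group-theoretical \cite{Nik}.
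\end{example}

\subsection{Actions on division algebras}

Let $D$ be a division algebra with center $Z$, possibly of infinite dimension over $Z$. Write $D\Bim$ for the monoidal category of $D$-bimodules. For a bimodule $M$, let $|M|$ be its dimension as a right $D$-vector space. Let $M^D$ and $M^Z$ be the sets of elements that commute with $D$ and with $Z$. Since $D$ is a simple bimodule with endomorphism field $Z$,
\begin{equation}\label{Eqn:Centralizer}
\Hom(D,M)=M^D,\qquad\text{and}\qquad M^D\otimes_ZD\to M\ \text{ is injective.}
\end{equation}

\begin{definition}
An \emph{action} of a fusion category $\s C$ on $D$ is a monoidal functor $\Phi:\s C\to D\Bim$. It is \emph{inner faithful} if, whenever it factors through a dominant tensor functor $\s C\to\s C'$ to a fusion category, that functor is an equivalence.
\end{definition}

Each $\Phi X$ is dualizable, so $X\mapsto|\Phi X|$ is a character of the Grothendieck ring with positive integer values. Hence $\s C$ is integral and $|\Phi X|=\dim X$. Since a proper quotient has smaller dimension, every action factors through an inner faithful action of a quotient. Throughout the paper we write
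\[n=\dim\s C,\qquad P=\Phi(\Reg),\qquad \s Z=\s Z(\s C).\]

\begin{example}\label{Eg:Teich}
Let $L/K$ be a Galois extension with group $G$, where $K\supseteq\kk$, and let $\omega\in Z^3(G;\kk^\times)$. Sanford and Snyder define $\Vec_L^\omega(G)$ by twisting the associator of the category of $K$-linear $L$-bimodules by $\omega$. Sending $g$ to the bimodule $L_g$ gives a monoidal functor $\Vec_G^\omega\to\Vec_L^\omega(G)$. If $\omega$ vanishes in $H^3(K;\bb G_m)$, then $\Vec_L^\omega(G)$ is the category of $K$-linear bimodules over a central division algebra $D$ with center $L$ \cite[Prop 5.4 and Thm 5.8]{SS}. So $\Vec_G^\omega$ acts on $D$.
\end{example}

\begin{example}\label{Eg:Hopf}
Let $H$ be a semisimple Hopf algebra and let $D$ be a left $H$-module algebra. Finite dimensional left $H$-comodules form a fusion category $\s C$, which acts on $D$ by
\[\Phi V=D\otimes V,\qquad a(b\otimes v)c=ab\,(v_{-1}\cdot c)\otimes v_0.\]
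The monoidal structure sends $(1\otimes v)\otimes_D(1\otimes w)$ to $1\otimes v\otimes w$. The regular comodule $H$ is isomorphic to $\Reg$. It is an algebra in $\s C$, and $P=\Phi(H)$ is the smash product $D\#H$.
\end{example}

We will use the following theorem of Skryabin and Van Oystaeyen \cite[Thm 2.2]{SVO}. Over any field, an action of a finite dimensional Hopf algebra on a right Ore domain extends uniquely to its division ring of fractions. By Posner's theorem, a PI domain of PI degree $d$ is an Ore domain whose ring of fractions has dimension $d^2$ over its center.

\section{The algebra of intertwiners}\label{Sec:Intertwiners}

Fix an action $\Phi$ of $\s C$ on $D$, and extend it to $\widehat{\s C}$ so that it preserves direct sums.

\subsection{The construction}

\begin{definition}
The \emph{algebra of intertwiners} of $\Phi$ is
\[R=R_\Phi=\bigoplus_X X\otimes\Hom_{D\Bim}(\Phi X,D)\in\widehat{\s C},\]
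where $X$ runs over the simple objects. We write $\varepsilon:\Phi R\to D$ for evaluation.
\end{definition}

For $X\in\widehat{\s C}$ and $Y\in\s C$, the assignment $f\mapsto(1\otimes\varepsilon)\Phi f$ is a bijection
\begin{equation}\label{Eqn:Adj}
\Hom_{\widehat{\s C}}(X,Y\otimes R)\cong\Hom_{D\Bim}(\Phi X,\Phi Y).
\end{equation}
This holds for $Y=\1$ by construction, and for general $Y$ by rigidity. The same is true with $R\otimes Y$ in place of $Y\otimes R$. So there are unique morphisms $\eta:\1\to R$, $\mu:R\otimes R\to R$ and $\sigma_Y:R\otimes Y\to Y\otimes R$ such that
\begin{equation}\label{Eqn:Structure}
\varepsilon\circ\Phi\eta=1,\qquad \varepsilon\circ\Phi\mu=\varepsilon\otimes\varepsilon,\qquad(1\otimes\varepsilon)\circ\Phi\sigma_Y=\varepsilon\otimes1,
\end{equation}
and $\sigma_Y$ is invertible. These morphisms make $R$ a commutative algebra in $\widehat{\s Z}$, as in \cite{BN}. Each axiom is checked by applying $\Phi$ and composing with $\varepsilon$.

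For any commutative algebra $B$ in $\widehat{\s Z}$, let $\s C[B]$ be the monoidal category of free $B$-modules. It has the same objects as $\s C$, and its morphisms from $X$ to $Y$ are the maps $X\to Y\otimes B$. Composition uses the multiplication of $B$, and the tensor product uses the multiplication and the half-braiding. By \eqref{Eqn:Adj} and \eqref{Eqn:Structure}, the action extends to a fully faithful monoidal functor $\s C[R]\to D\Bim$.

\begin{lemma}\label{Lem:Faithful}
Consider subalgebras of $R$ in $\widehat{\s Z}$.
\begin{enumerate}[(i)]
\item If the only finite subalgebra is $\1$, then $\Phi$ is inner faithful.
\item If $\Phi$ is inner faithful, then the only finite \'etale subalgebra is $\1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $\Phi$ factors through a dominant functor $\pi:\s C\to\s C'$. The construction above, applied to $\pi$, gives a finite algebra $\bigoplus_X X\otimes\Hom(\pi X,\1)$ in $\s Z$. It is a subalgebra of $R$, so it equals $\1$. By the analogue of \eqref{Eqn:Adj}, $\pi$ is fully faithful and hence an equivalence.

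(ii) Let $B\subseteq R$ be a finite \'etale subalgebra. The idempotent completion of $\s C[B]$ is the category $\s C_B$ of all $B$-modules, which is semisimple and rigid. The endomorphism algebra of its unit is $\Hom_{\s C}(\1,B)$. This is a finite dimensional $\kk$-subalgebra of the field $\Hom_{\widehat{\s C}}(\1,R)=Z$, so it equals $\kk$. Thus $\s C_B$ is a fusion category, and $\Phi$ factors through the dominant functor $\s C\to\s C_B$. This functor is an equivalence only if $B=\1$.
\end{proof}

\subsection{Finiteness and separability}

\begin{lemma}\label{Lem:Section}
Every nonzero bimodule map $\Phi X\to D$ with $X\in\s C$ has a section.
\end{lemma}

\begin{proof}
Let $\s Q$ be the category of subquotients of the bimodules $\Phi X$. Its objects have finite length, its simple objects are the composition factors of $P$, and it is stable under $\Phi X\otimes_D-$. For $M\in\s Q$ put
\[h(M)=\dim_Z\Hom(P,M),\]
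where $Z$ acts by right multiplication on $M$. This is finite by duality and \eqref{Eqn:Centralizer}. By duality and \eqref{Eqn:Reg} we have $h(\Phi X\otimes_DM)=(\dim X)\,h(M)$.

Let $r$ be the largest value of $h(S)/|S|$ on the simple objects of $\s Q$. Left exactness of $\Hom(P,-)$ gives $h(M)\leq r|M|$ for every $M$. Call $M$ \emph{extremal} if equality holds. If $M$ is extremal, then so is $\Phi X\otimes_DM$. If $M$ is extremal and $0\to M'\to M\to M''\to0$ is exact, then
\[r|M|=h(M)\leq h(M')+h(M'')\leq r|M'|+r|M''|=r|M|.\]
So $M'$ and $M''$ are extremal, and $\Hom(P,-)$ takes this sequence to an exact one.

Choose an extremal simple object $S$, and say it is a subquotient of $\Phi Y$. The bimodule $S^\vee$ of right $D$-linear maps $S\to D$ is a subquotient of $\Phi(Y^*)$. Hence $S^\vee\otimes_DS$ is extremal. It surjects onto $D$ by evaluation, so $D$ is extremal, and therefore so is every $\Phi X$.

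A nonzero map $\Phi X\to D$ is surjective, so it induces a surjection $\Hom(P,\Phi X)\to\Hom(P,D)$. Since $D$ is a direct summand of $P$, the map has a section.
\end{proof}

\begin{definition}
The \emph{field of constants} of $\Phi$ is $K=\Hom_{\widehat{\s Z}}(\1,R)$. By \eqref{Eqn:Structure}, it is the subfield of those $z\in Z$ which act in the same way on the left and on the right of every $\Phi X$.
\end{definition}

\begin{proposition}\label{Prop:Etale}
The algebra $R$ is a connected \'etale algebra in $\s Z_K$. In particular, $[Z:K]$ is finite.
\end{proposition}

\begin{proof}
First we show that $R$ has no nonzero proper right ideal $J$ in $\widehat{\s C}$. Choose a nonzero map $f:X\to J$ with $X\in\s C$. By Lemma \ref{Lem:Section} and \eqref{Eqn:Adj}, there is a map $t:\1\to X\otimes R$ with $\mu(f\otimes1)t=\eta$. So $J$ contains the unit, and $J=R$.

It follows that $R$ is a simple right $R$-module in $\widehat{\s Z}$, with endomorphism field $K$. Let $Y\in\s Z$. Any $m$ elements of $\Hom_{\widehat{\s Z}}(\1,Y\otimes R)$ that are independent over $K$ give an injective module map $R^{\oplus m}\to Y\otimes R$. Forgetting half-braidings and applying $\Hom_{\widehat{\s C}}(\1,-)$ gives a $Z$-linear injection $Z^m\to(\Phi Y)^D$. So $m\leq\dim Y$ by \eqref{Eqn:Centralizer}. Thus all multiplicity spaces of $R$ are finite dimensional over $K$. The multiplication is $K$-bilinear by commutativity, so $R$ is a connected algebra in $\s Z_K$.

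It remains to prove separability, for which we argue as in \cite[\S3]{FRS}. Let $\tau:R\to\1$ be the morphism in $\s Z_K$ obtained as the partial trace of $\mu$ over its second input. Then $\tau\eta=\dim R$, which is nonzero. The kernel of the pairing $\tau\mu$ is a proper right ideal, so the pairing is nondegenerate. It is symmetric by cyclicity of the trace. Let $e$ be the inverse copairing. Associativity gives $ae'\otimes e''=e'\otimes e''a$. Computing the trace that defines $\tau$ with the duality $(\tau\mu,e)$ gives $\tau(a)=\tau(ae'e'')$. Hence $e'e''=1$.
\end{proof}

\section{Splitting the algebra of intertwiners}\label{Sec:Splitting}

\begin{theorem}\label{Thm:Structure}
Let $\Phi$ be an inner faithful action of a fusion category $\s C$ on a division algebra $D$, with field of constants $K$. There are a finite Galois extension $L/K$ with group $G$ and a fully faithful braided tensor functor $T:\Rep(G)\to\s Z(\s C)$ such that $R_\Phi\cong T(L)$ as algebras. Here $L$ is regarded as a representation of $G$ over $\kk$. In particular,
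\[\Hom_{D\Bim}(\Phi X,\Phi Y)\cong\Hom_{\widehat{\s C}}\big(X,Y\otimes T(L)\big).\]
\end{theorem}

\begin{proof}
By Proposition \ref{Prop:Etale} and Lemma \ref{Lem:Etale}(i), there is a connected \'etale algebra $B\in\s Z$ with
\[R\otimes_K\overline K\cong B\otimes_\kk\overline K.\]
An element $\gamma\in\Gal(\overline K/K)$ acts on the left side by $1\otimes\gamma$. By Lemma \ref{Lem:Etale}(ii), it acts on the right side by $\rho(\gamma)\otimes\gamma$ for some $\rho(\gamma)\in\Aut(B)$. The map $\rho$ is a continuous homomorphism to a finite group. Let $G$ be its image, and let $L$ be the fixed field of its kernel. Taking Galois invariants gives
\begin{equation}\label{Eqn:Descent}
R\cong(B\otimes_\kk L)^G.
\end{equation}
In particular, $R$ contains the algebra $B^G$, which is finite and \'etale by Lemma \ref{Lem:Etale}(iii). Since $\Phi$ is inner faithful, Lemma \ref{Lem:Faithful}(ii) gives $B^G=\1$. Now Lemma \ref{Lem:Etale}(iv) provides $T$, and \eqref{Eqn:Descent} says that $R\cong T(L)$.
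\end{proof}

If $A$ is an algebra in $\s C$, then $\Phi A$ is a ring containing $D$. We call $A$ \emph{indecomposable} if its only $A$-bimodule endomorphisms in $\s C$ are scalars.

\begin{corollary}\label{Cor:Simple}
If $\Phi$ is inner faithful and $A$ is an indecomposable separable algebra in $\s C$, then $\Phi A$ is a simple Artinian ring.
\end{corollary}

\begin{proof}
By separability, every $\Phi A$-module is a summand of a module induced from $D$, and so it is projective. Thus $\Phi A$ is semisimple, and we must show that it has no nontrivial central idempotents.

For $Y\in\widehat{\s Z}$, let $U(Y)$ be the space of $A$-bimodule maps $A\to A\otimes Y$. Here the right action on the target uses the half-braiding of $Y$. The functor $U$ is linear and preserves direct sums. If $Y$ is a commutative algebra, then $U(Y)$ is the commutative algebra of bimodule endomorphisms of $A$ in $\s C[Y]$. So the center of $\Phi A$ is $U(R)$, which by \eqref{Eqn:Descent} is $(U(B)\otimes L)^G$.

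Since $U(B)$ is a finite dimensional commutative algebra and $\kk$ is algebraically closed, every idempotent of $U(B)\otimes L$ lies in $U(B)$. A $G$-invariant one therefore lies in $U(B)^G=U(B^G)=U(\1)=\kk$.
\end{proof}

\subsection{Artin's lemma for Hopf algebras}

\begin{lemma}\label{Lem:HopfFaithful}
In Example \ref{Eg:Hopf}, the action $\Phi$ is inner faithful if and only if no nonzero Hopf ideal of $H$ annihilates $D$.
\end{lemma}

\begin{proof}
If a Hopf ideal $I$ annihilates $D$, then $\Phi$ factors through the category of $H/I$-comodules. This proves one direction.

Suppose now that no nonzero Hopf ideal annihilates $D$, and let $B\subseteq R$ be a finite subalgebra. Its underlying vector space is a finite dimensional algebra. By \eqref{Eqn:Structure}, the map $\lambda(b)=\varepsilon(1\otimes b)$ is an algebra homomorphism from it to $D$. The image is a finite dimensional domain over $\kk$, so $\lambda$ takes values in $\kk$. Right $D$-linearity of $\varepsilon$ now says that
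\[\lambda(b_0)\,b_{-1}\cdot c=\lambda(b)\,c\qquad\text{for all }b\in B\text{ and }c\in D.\]
So the left coideal $J=\{\lambda(b_0)b_{-1}:b\in B\}$ acts on $D$ through the counit $\epsilon$ of $H$.

The space $J^+=\{h-\epsilon(h):h\in J\}$ satisfies $\Delta J^+\subseteq H\otimes J^++J^+\otimes H$. It therefore generates a bi-ideal that annihilates $D$. Bi-ideals of finite dimensional Hopf algebras are Hopf ideals, so $J^+=0$. This means that $\lambda:B\to\1$ is a map of comodules. By \eqref{Eqn:Adj}, the inclusion $B\to R$ equals $\eta\lambda$, and so $B=\1$. We conclude by Lemma \ref{Lem:Faithful}(i).
\end{proof}

\begin{theorem}\label{Thm:Artin}
If a semisimple Hopf algebra $H$ acts inner faithfully on a division algebra $D$, then $D\#H$ is simple, $[D:D^H]=\dim H$, and $D/D^H$ is Hopf--Galois.
\end{theorem}

\begin{proof}
The comodule algebra $H$ is indecomposable, because its only coinvariant elements are scalars. It is separable with $e=S(t_1)\otimes t_2$, where $t$ is the normalized integral. By Lemma \ref{Lem:HopfFaithful} and Corollary \ref{Cor:Simple}, the ring $D\#H$ is simple Artinian.

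Its simple module $D$ has commutant $D^H$, acting on the right. So $D$ is finite dimensional over $D^H$, and $D\#H\cong\End(D_{D^H})$. This is the Hopf--Galois condition \cite[Thm 8.3.3]{Mon}. Comparing dimensions over $D$ gives $[D:D^H]=\dim H$.
\end{proof}

\begin{corollary}\label{Cor:Prime}
If a semisimple Hopf algebra $H$ acts inner faithfully on a right Ore domain $A$, then $A\#H$ is prime and acts faithfully on $A$. In particular, $H$ acts faithfully.
\end{corollary}

\begin{proof}
Extend the action to the division ring of fractions $D$. The ring $D\#H$ is spanned by $H$ as a right $D$-module, so each of its elements has the form $xa^{-1}$ with $x\in A\#H$ and $a\in A$. Thus $A\#H$ is a right order in a simple Artinian ring, and it is prime by Goldie's theorem. The module $A$ is isomorphic to the nonzero left ideal $(A\#H)t$, so it is faithful.
\end{proof}

\begin{example}
Both hypotheses on $\kk$ and $H$ are needed. Over $\bb R$, the group $A_5$ acts faithfully on the quaternions by conjugation, and the degree over the invariants is $4$. Over $\kk$, Sweedler's four dimensional Hopf algebra acts inner faithfully on $\kk(x)$ through the operators $f\mapsto f(-x)$ and $f\mapsto(f(x)-f(-x))/2x$. The degree over the invariants is $2$.
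\end{example}

\section{Central division algebras}\label{Sec:Central}

\subsection{The size of the Galois group}

Let $\Phi$ be inner faithful, and let $L/K$ and $G$ be as in Theorem \ref{Thm:Structure}.

\begin{proposition}\label{Prop:Count}
We have $|G|\leq n$, with equality if and only if $P^Z$ is spanned over $D$ by $P^D$. When equality holds, $\s C\simeq\s C(G,\omega,F,\psi)$ with $[G:F]=[Z:K]$.
\end{proposition}

\begin{proof}
Computing the dimension of $R\in\s Z_K$ after forgetting to $\s C_K$ gives
\[|G|=\dim R=\dim_K\Hom_{\widehat{\s C}}(\Reg,R)=\dim_KP^D=[Z:K]\dim_ZP^D.\]
By \eqref{Eqn:Centralizer}, the span of $P^D$ is a sub-bimodule of $P^Z$ of dimension $\dim_ZP^D$. So the first assertion will follow once we show that
\begin{equation}\label{Eqn:PZ}
|P^Z|=n/[Z:K].
\end{equation}

Let $\widetilde Z$ be a normal closure of $Z/K$. Then $D\otimes_K\widetilde Z=\prod_\alpha D_\alpha$, where $\alpha$ runs over the $K$-embeddings $Z\to\widetilde Z$ and each $D_\alpha=D\otimes_{Z,\alpha}\widetilde Z$ is simple Artinian. Correspondingly $P\otimes_K\widetilde Z=\bigoplus P_{\alpha\beta}$, where $P_{\alpha\beta}$ is a $D_\alpha$-$D_\beta$-bimodule. Define
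\[p_{\alpha\beta}=\frac1n\cdot\frac{\mathrm{length}(P_{\alpha\beta})}{\mathrm{length}(D_\beta)},\]
with lengths taken as right $D_\beta$-modules.

Such ratios of lengths multiply under tensor products, and $P\otimes_DP\cong P^{\oplus n}$ by \eqref{Eqn:Reg}. So the matrix $p$ is idempotent. Its columns sum to $1$ because $|P|=n$. It is invariant under $\Gal(\widetilde Z/K)$, which permutes the embeddings transitively, so its rows also sum to $1$. A doubly stochastic idempotent is an orthogonal projection, and it averages over the blocks of a partition.

This partition is Galois invariant. Hence there is an intermediate field $K\subseteq K'\subseteq Z$ such that two embeddings lie in the same block exactly when they agree on $K'$. Elements of $K'$ then act in the same way on both sides of $P$, so $K'=K$. There is thus a single block, and $p_{\alpha\beta}=1/[Z:K]$ for all $\alpha$ and $\beta$. Since $P^Z\otimes_K\widetilde Z=\bigoplus_\alpha P_{\alpha\alpha}$, we obtain \eqref{Eqn:PZ}.

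If $|G|=n$, then Theorem \ref{Thm:DGNO} applies to $T$. By \eqref{Eqn:FixedF} we get $Z=\Hom_{\widehat{\s C}}(\1,T(L))\cong L^F$, and so $[Z:K]=[G:F]$.
\end{proof}

\begin{theorem}\label{Thm:Categories}
For a fusion category $\s C$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\s C$ is group-theoretical.
\item $\s C$ acts inner faithfully on a field.
\item $\s C$ acts inner faithfully on a central division algebra.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (ii) implies (iii). If $D$ is central, then $P^Z$ is a module over the simple algebra $D\otimes_ZD^{\mathrm{op}}$, so it is a direct sum of copies of $D$. Proposition \ref{Prop:Count} then shows that (iii) implies (i).

Now let $\s C=\s C(G,\omega,F,\psi)$ and $K=\kk(t)$. By the Riemann existence theorem there is a Galois extension $L/K$ with group $G$. By Tsen's theorem $H^3(K;\bb G_m)=0$, and finite extensions of $K$ have trivial Brauer group. So Example \ref{Eg:Teich} gives an action $\Phi_0$ of $\Vec_G^\omega$ on $L$. Its algebra of intertwiners is $\1\otimes L$, with half-braiding given by the Galois action. In other words, it is $L$ regarded as an ind-object of the standard subcategory $\Rep(G)\subseteq\s Z(\Vec_G^\omega)$.

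Let $A=\kk^\psi[F]$. The ring $E=\Phi_0A$ is a crossed product of $L$ by $F$, so it is a matrix algebra over $L^F$. Applying $\Phi_0$ to $A$-bimodules gives an action
\[\Phi:\s C\to E\Bim\simeq L^F\Bim.\]
By \eqref{Eqn:Adj}, the $E$-bimodule maps $\Phi_0X\to E$ correspond to the $A$-bimodule maps $X\to A\otimes R_{\Phi_0}$. So $R_\Phi=A\otimes R_{\Phi_0}$, with evaluation $1\otimes\varepsilon$. The multiplication and half-braiding are determined by \eqref{Eqn:Structure}, so they are the ones transported along the equivalence of centers in Section \ref{Sec:GT}.

Finite subalgebras of $R_\Phi$ therefore correspond to finite dimensional $G$-stable $\kk$-subalgebras of $L$. The only one is $\kk$, so $\Phi$ is inner faithful by Lemma \ref{Lem:Faithful}(i).
\end{proof}

\begin{remark}
Suppose that $D$ is central. Every $P_{\alpha\beta}$ is nonzero, so every simple $K$-linear $D$-bimodule occurs in $P$. Thus $\Phi$ is dominant onto the category of $K$-linear $D$-bimodules, which is an invertible fusion category over $K$ in the sense of \cite{SS}.
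\end{remark}

\begin{corollary}\label{Cor:Degree}
Suppose that a semisimple Hopf algebra $H$ acts inner faithfully on a PI domain of PI degree $d$. Then the dimension of every simple $H^*$-module divides $d^2$. If $d$ is coprime to $\dim H$, then $H$ is a group algebra.
\end{corollary}

\begin{proof}
Pass to the ring of fractions $D$. The category of comodules is $\s C(G,\omega,F,\psi)$ with $|F|=n/[Z:K]$, by Proposition \ref{Prop:Count}. Elements of $K$ commute with $H$ inside $D\#H$, so $K\subseteq D^H$. By Theorem \ref{Thm:Artin},
\[d^2[Z:K]=[D:K]=n\,[D^H:K].\]
So $|F|$ divides $d^2$ as well as $n$. The dimensions of the simple comodules divide $|F|$, and both claims follow.
\end{proof}

The case $d=1$ is the characteristic zero theorem of \cite{EW1}. In \cite{CEW} the last assertion was proved when $\dim H$ is coprime to $d!$.

\subsection{Realizing group-theoretical Hopf algebras}

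Not every action of the category of $H$-comodules comes from an $H$-module algebra, so the converse for Hopf algebras needs a separate construction. We will twist a semisimple $H$-module algebra by a generic torsor.

\begin{lemma}\label{Lem:Generic}
Let $E$ be a finite dimensional $H$-module algebra, and let a linear algebraic group $\Gamma$ act on $E$ by $H$-linear algebra automorphisms. Suppose that $\dim E$ divides the dimension of every finite dimensional $\Gamma$-equivariant right $E$-module. Then there is an $H$-module division algebra $D$ over a field $K\supseteq\kk$ which becomes isomorphic to $E$ after extension of scalars.
\end{lemma}

\begin{proof}
Choose a representation $W$ of $\Gamma$ with a dense open subset that is a $\Gamma$-torsor over a variety \cite[Rem 1.4]{Tot}. Put $K=\kk(W)^\Gamma$ and $D=(E\otimes\kk(W))^\Gamma$. By descent along the torsor, $D\otimes_K\kk(W)=E\otimes\kk(W)$.

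Let $J$ be a right ideal of $D$, and put
\[\s J=\big(J\otimes_K\kk(W)\big)\cap\big(E\otimes\kk[W]\big).\]
This is a finitely generated $\kk[W]$-module of rank $\dim_KJ$, with compatible actions of $E$ and $\Gamma$. Its rank is the alternating sum of the dimensions of the groups $\mathrm{Tor}_i^{\kk[W]}(\s J,\kk)$ at the origin. Each of these is an equivariant $E$-module. So $\dim_KD=\dim E$ divides $\dim_KJ$, and $J$ is either $0$ or $D$.
\end{proof}

Let $H$ be group-theoretical of dimension $n$. Then there is a separable algebra $A$ in $\Rep(H)$ whose category of bimodules is a pointed fusion category. Let $\s M$ be the category of right $A$-modules in $\Rep(H)$. Let $\s N$ be the category of right $A$-modules in $\Vec$, and let $\Theta:\s M\to\s N$ be the forgetful functor. The bimodules act on both $\s M$ and $\s N$. We write this as a left action $x\mapsto gx$ of a category $\Vec_G^\omega$, where $|G|=n$.

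The category $\s M$ is a Morita equivalence, and $\s N=\Vec\boxtimes_{\Rep(H)}\s M$. This has two consequences \cite[\S7.12]{EGNO}. First, $G$ is transitive on the simple objects of $\s M$ and on those of $\s N$. Second,
\begin{equation}\label{Eqn:RankOne}
\text{every $\Vec_G^\omega$-module functor }\s M\to\s N\text{ is a sum of copies of }\Theta.
\end{equation}

Write $\|x\|$ for the length of $x\in\s N$. Let $\{m_i\}_{i\in I}$ be the simple objects of $\s M$, and set
\[m_0=\bigoplus_{i\in I}m_i,\qquad\ell=\|\Theta m_0\|,\qquad s=n\ell,\qquad V=\kk^s,\qquad m=m_0\otimes V.\]
The algebra $E=\End_{\s N}(\Theta m)$ is an $H$-module algebra under the adjoint action. For each simple $H$-module $X$ we have $\Hom_H(X,E)=\Hom_{\s M}(X\otimes m,m)\neq0$. So $H$ acts faithfully on $E$.

Consider pairs $(g,u)$, where $g\in G$ and $u:gm\to m$ is an isomorphism in $\s M$. Multiply them by the rule
\[(g,u)(h,v)=\big(gh,\ u\circ g(v)\circ a_{g,h}\big),\]
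where $a_{g,h}$ is the module associator. This product is associative up to scalars. So the pairs modulo scalars form an algebraic group $\Gamma$, which is an extension of $G$ by $\GL(V)^I/\kk^\times$. It acts on $E$ by the $H$-linear automorphisms $f\mapsto u\circ g(f)\circ u^{-1}$.

\begin{lemma}\label{Lem:Divisible}
The dimension of every finite dimensional $\Gamma$-equivariant right $E$-module is divisible by $\dim E$.
\end{lemma}

\begin{proof}
The object $\Theta m$ contains all simple objects of $\s N$ with the same positive multiplicity. So each right $E$-module has the form $\Hom(\Theta m,x)$ for some $x\in\s N$, and its dimension is proportional to $\|x\|$. The module $E$ corresponds to $\Theta m$, which has length $s\ell$. We must therefore show that $s\ell$ divides $\|x\|$.

An equivariant structure has the form $f\mapsto\xi(g,u)\circ g(f)\circ u^{-1}$ for unique isomorphisms $\xi(g,u):gx\to x$. They satisfy $\xi(g,cu)=c\,\xi(g,u)$ for scalars $c$, and
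\begin{equation}\label{Eqn:Xi}
\xi\big((g,u)(h,v)\big)=\xi(g,u)\circ g\big(\xi(h,v)\big)\circ a_{g,h}.
\end{equation}
In particular, $\GL(V)^I$ acts on $x$. Decompose $x=\bigoplus x_\lambda$ under its center $\bb T=(\kk^\times)^I$. The weights $\lambda\in\bb Z^I$ that occur satisfy $\sum_i\lambda_i=1$, and $G$ permutes the summands. Let $G_\lambda$ be the stabilizer of $\lambda$. It is enough to prove, for each weight $\lambda$ and each prime $p$, that
\begin{equation}\label{Eqn:Goal}
v_p\big([G:G_\lambda]\cdot\|x_\lambda\|\big)\geq v_p(s\ell).
\end{equation}

A representation of $\GL(V)$ on which the scalars act with weight $a$ has dimension divisible by $s/\gcd(s,a)$, as one sees by taking its determinant. Choose $i$ with $p\nmid\lambda_i$, and let $q$ be the largest power of $p$ dividing $n$.

Suppose first that $q\nmid\lambda_j$ for some $j\neq i$. Using the $i$th and $j$th copies of $\GL(V)$, we get $v_p\|x_\lambda\|\geq 2v_p(s)-v_p(n)=v_p(s\ell)$, as required.

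Otherwise $\lambda=\delta_i+q\nu$, where $\delta_i$ is the $i$th basis vector and $\sum_j\nu_j=0$. Let $S$ be a Sylow $p$-subgroup of $G_\lambda$. If $q=1$, then $S$ is trivial. If $q>1$, then $i$ is the only index with $p\nmid\lambda_i$. In both cases $S$ fixes $i$ and $\nu$.

Decompose $x_\lambda=\bigoplus_\pi y_\pi\otimes\pi$ under the diagonal copy of $\GL(V)$. Each irreducible representation $\pi$ that occurs has weight one, so $s$ divides $\dim\pi$. It remains to show that $v_p([G:G_\lambda]\cdot\|y\|)\geq v_p(\ell)$ for each $y=y_\pi$.

The pairs $(g,u\otimes1_V)$, with $g\in S$ and $u:gm_0\to m_0$, commute with the diagonal $\GL(V)$. So they give isomorphisms $\xi(g,u):gy\to y$ satisfying \eqref{Eqn:Xi}. Modulo scalars, these pairs form an extension of $S$ by $\bb T/\kk^\times$. The obstruction to extending the invariant character $\nu$ to this group lies in $H^2(S;\kk^\times)$, which is killed by $q$. Hence $q\nu$ extends to a character $\chi$.

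Replace $\xi$ by $\chi^{-1}\xi$. Equation \eqref{Eqn:Xi} still holds, and $\bb T$ now acts on $y$ with weight $\delta_i$. Thus $\xi(g,u)$ depends only on the component $gm_i\to m_i$ of $u$, and does so linearly. This is exactly a $\Vec_S^\omega$-module structure on the functor
\[Y:\s M\to\s N,\qquad Y(z)=\Hom(m_i,z)\otimes y.\]
The induced functor $\bigoplus_{g\in G/S}g\circ Y\circ g^{-1}$ is a $\Vec_G^\omega$-module functor. By \eqref{Eqn:RankOne} it is a sum of copies of $\Theta$. Evaluating it at $m_0$ shows that $\ell$ divides $[G:S]\cdot\|y\|$. Since $[G_\lambda:S]$ is prime to $p$, this proves \eqref{Eqn:Goal}.
\end{proof}

\begin{theorem}\label{Thm:Hopf}
For a semisimple Hopf algebra $H$, the following are equivalent.
\begin{enumerate}[(i)]
\item $H$ is group-theoretical.
\item $H$ acts inner faithfully on a central division algebra.
\item $H$ acts inner faithfully on a PI domain.
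\end{enumerate}
\end{theorem}

\begin{proof}
Conditions (ii) and (iii) are equivalent by passing to rings of fractions. Lemma \ref{Lem:HopfFaithful} and Theorem \ref{Thm:Categories} show that (ii) implies (i). If (i) holds, then Lemmas \ref{Lem:Generic} and \ref{Lem:Divisible} give a division algebra of finite dimension over a field $K$. The action of $H$ on it is faithful, because the action on $E$ is.
\end{proof}

\section{Reduction modulo primes}\label{Sec:Reduction}

Proposition \ref{Prop:Count} does not require $D$ to be central. It requires only a condition on $P$, and for Hopf actions that condition is first-order. This lets us treat algebras that become PI in positive characteristic without developing the theory there.

Let $S\subseteq\kk$ be a finitely generated subring. For a maximal ideal $\mm$, let $\kk_\mm$ be an algebraic closure of $S/\mm$. A subscript $\mm$ will denote base change from $S$ to $\kk_\mm$.

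\begin{proposition}\label{Prop:Ultra}
Let $H=H_S\otimes_S\kk$ be semisimple, where $H_S$ is a Hopf algebra that is free over $S$. If every $H_\mm$ acts faithfully on a PI domain over $\kk_\mm$, then $H$ is group-theoretical.
\end{proposition}

\begin{proof}
Each $H_\mm$ acts faithfully on a central division algebra $D_\mm$, by passing to fractions. Choose an ultrafilter on the set of maximal ideals that contains $\{\mm:a\notin\mm\}$ for every nonzero $a\in S$. This is possible because $S$ is a Jacobson domain. The ultraproduct $\kk'$ of the $\kk_\mm$ is algebraically closed and contains $S$, so it has characteristic zero. The ultraproduct $D'$ of the $D_\mm$ is a division algebra over $\kk'$. The semisimple Hopf algebra $H'=H_S\otimes_S\kk'$ acts faithfully on it.

Let $n=\dim H$. Since $D_\mm$ is central, the following statement holds for the bimodule $D_\mm\#H_\mm$. There are $n$ elements commuting with $D_\mm$ whose span over $D_\mm$ contains every element commuting with the center of $D_\mm$. By \L o\'s's theorem the same statement holds for $D'\#H'$. Lemma \ref{Lem:HopfFaithful} and Proposition \ref{Prop:Count}, applied over $\kk'$, show that $H'$ is group-theoretical.

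Both $H$ and $H'$ are base extensions of one Hopf algebra over the algebraic closure of the fraction field of $S$. An extension of algebraically closed fields does not change the fusion subcategories of the center, or whether they are Tannakian. So $H$ is group-theoretical by Theorem \ref{Thm:DGNO}.
\end{proof}

\begin{definition}
An algebra $A$ is \emph{PI modulo primes} if $A=A_S\otimes_S\kk$, where $S\subseteq\kk$ is finitely generated, $A_S$ is a finitely presented $S$-algebra that is free as an $S$-module, and every $A_\mm$ is a PI domain. It is \emph{Azumaya modulo primes} if, in addition, every $A_\mm$ is Azumaya over its center.
\end{definition}

Both properties persist when $S$ is enlarged.

\begin{theorem}\label{Thm:Reduction}
Let $A$ be a Noetherian domain with division ring of fractions $Q$. A semisimple Hopf algebra $H$ is group-theoretical in each of the following cases.
\begin{enumerate}[(i)]
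\item $A$ is PI modulo primes, and $H$ acts inner faithfully on $A$.
\item $A$ is Azumaya modulo primes, and $H$ acts inner faithfully on $Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
In both cases $H$ acts on $Q$. Let $\rho:Q\to Q\otimes H^*$ be the corresponding coaction, which is an algebra map. By Corollary \ref{Cor:Prime}, there is a faithful finite dimensional $H$-submodule $U\subseteq Q$ containing a set of generators of $A$. In case (i) we take $U\subseteq A$. Write $U\subseteq Ab^{-1}$ with $0\neq b\in A$, taking $b=1$ in case (i).

Any finite set of identities in $Q$ follows from finitely many identities in $A$, by the Ore condition. Enlarge $S$ to contain their coefficients, together with the inverse of one nonzero coefficient of each denominator. The identities then hold in the ring of fractions $D_\mm$ of every $A_\mm$. In this way, after enlarging $S$ so that $H$ and $U$ are defined over it, we obtain the following data for every $\mm$:
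\begin{itemize}
\item a faithful $H_\mm$-module $U_\mm\subseteq A_\mm b^{-1}\subseteq D_\mm$;
\item an algebra map $\rho_\mm:A_\mm\to D_\mm\otimes H_\mm^*$ such that $\rho_\mm(b)$ is invertible, and such that the coaction on $U_\mm$ sends $ab^{-1}$ to $\rho_\mm(a)\rho_\mm(b)^{-1}$.
\end{itemize}
We claim that $\rho_\mm$ extends to a subalgebra of $D_\mm$ containing $b^{-1}$. In case (i) there is nothing to prove.

In case (ii), let $c$ be the reduced norm of $b$. It acts bijectively on any $A_\mm$-module on which $b$ does. Indeed, we may check this after a faithfully flat extension of the center that splits $A_\mm$. Then $b$ acts as an invertible matrix with commuting entries. The entries of its inverse lie in their double commutant, which is commutative, so its determinant $c$ is invertible. Applying this to the module $D_\mm\otimes H_\mm^*$ shows that $\rho_\mm(c)$ is invertible. So $\rho_\mm$ extends to $A_\mm[c^{-1}]$, which contains $b^{-1}$. This proves the claim.

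Let $B_\mm\subseteq D_\mm$ be the subalgebra generated by $U_\mm$. The extension of $\rho_\mm$ maps $B_\mm$ into $B_\mm\otimes H^*_\mm$. It satisfies the coaction axioms, because it does so on generators. Thus $H_\mm$ acts faithfully on the PI domain $B_\mm$, and Proposition \ref{Prop:Ultra} applies.
\end{proof}

\begin{corollary}\label{Cor:Tori}
A semisimple Hopf algebra is group-theoretical if it acts inner faithfully on the enveloping algebra of a finite dimensional Lie algebra, or on the division ring of fractions of a quantum torus or of a Weyl algebra.
\end{corollary}

\begin{proof}
All three kinds of algebra are Noetherian domains with finite presentations and monomial bases, and their reductions are domains. In positive characteristic, enveloping algebras are finite over their centers and Weyl algebras are Azumaya. The parameters of a quantum torus become roots of unity in $\kk_\mm$, so its reductions are Azumaya as well. Now apply Theorem \ref{Thm:Reduction}.
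\end{proof}

In particular, Nikshych's Hopf algebras do not act inner faithfully on the ring of fractions of any quantum torus, whatever its rank and parameters. Nor does any finite dimensional Hopf algebra containing one of them, since a Hopf ideal of a Hopf subalgebra generates a Hopf ideal of the whole algebra.

\begin{thebibliography}{DGNO07}

\bibitem[Art05]{Art} V. A. Artamonov, \emph{Actions of pointed Hopf algebras on quantum torus}, Ann. Univ. Ferrara Sez. VII \textbf{51} (2005).

\bibitem[BCF90]{BCF} J. Bergen, M. Cohen and D. Fischman, \emph{Irreducible actions and faithful actions of Hopf algebras}, Israel J. Math. \textbf{72} (1990).

\bibitem[BN11]{BN} A. Brugui\`eres and S. Natale, \emph{Exact sequences of tensor categories}, Int. Math. Res. Not. (2011).

\bibitem[CE17]{CE} J. Cuadra and P. Etingof, \emph{Finite dimensional Hopf actions on central division algebras}, Int. Math. Res. Not. (2017).

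\bibitem[CEW15]{CEW} J. Cuadra, P. Etingof and C. Walton, \emph{Semisimple Hopf actions on Weyl algebras}, Adv. Math. \textbf{282} (2015).

\bibitem[CFM90]{CFM} M. Cohen, D. Fischman and S. Montgomery, \emph{Hopf Galois extensions, smash products, and Morita equivalence}, J. Algebra \textbf{133} (1990).

\bibitem[CHR65]{CHR} S. U. Chase, D. K. Harrison and A. Rosenberg, \emph{Galois theory and Galois cohomology of commutative rings}, Mem. Amer. Math. Soc. \textbf{52} (1965).

\bibitem[DGNO07]{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Group-theoretical properties of nilpotent modular categories}, arXiv:0704.0195.

\bibitem[EGNO15]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor Categories}, Math. Surveys Monogr. \textbf{205}, Amer. Math. Soc., 2015.

\bibitem[EN]{EN} P. Etingof and C. Negron, \emph{Pointed Hopf actions on central simple division algebras}, Transform. Groups.

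\bibitem[ENO05]{ENO1} P. Etingof, D. Nikshych and V. Ostrik, \emph{On fusion categories}, Ann. of Math. \textbf{162} (2005).

\bibitem[ENO10]{ENO2} P. Etingof, D. Nikshych and V. Ostrik, \emph{Fusion categories and homotopy theory}, Quantum Topol. \textbf{1} (2010).

\bibitem[EW14]{EW1} P. Etingof and C. Walton, \emph{Semisimple Hopf actions on commutative domains}, Adv. Math. \textbf{251} (2014).

\bibitem[EW16]{EW2} P. Etingof and C. Walton, \emph{Finite dimensional Hopf actions on algebraic quantizations}, Algebra Number Theory \textbf{10} (2016).

\bibitem[FRS02]{FRS} J. Fuchs, I. Runkel and C. Schweigert, \emph{TFT construction of RCFT correlators I: partition functions}, Nuclear Phys. B \textbf{646} (2002).

\bibitem[Kir02]{Kir} A. Kirillov, Jr., \emph{Modular categories and orbifold models}, Comm. Math. Phys. \textbf{229} (2002).

\bibitem[KWZ22]{KWZ} E. Kirkman, R. Won and J. J. Zhang, \emph{Degree bounds for Hopf actions on Artin--Schelter regular algebras}, Adv. Math. \textbf{397} (2022).

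\bibitem[Mer96]{Mer} A. Merkurjev, \emph{Maximal indexes of Tits algebras}, Doc. Math. \textbf{1} (1996).

\bibitem[Mon93]{Mon} S. Montgomery, \emph{Hopf Algebras and Their Actions on Rings}, CBMS Regional Conf. Ser. in Math. \textbf{82}, Amer. Math. Soc., 1993.

\bibitem[Nik08]{Nik} D. Nikshych, \emph{Non-group-theoretical semisimple Hopf algebras from group actions on fusion categories}, Selecta Math. \textbf{14} (2008).

\bibitem[Ost03]{Ost} V. Ostrik, \emph{Module categories over the Drinfeld double of a finite group}, Int. Math. Res. Not. (2003).

\bibitem[Sch01]{Sch} P. Schauenburg, \emph{The monoidal center construction and bimodules}, J. Pure Appl. Algebra \textbf{158} (2001).

\bibitem[Skr07]{Skr} S. Skryabin, \emph{Projectivity and freeness over comodule algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem[SS24]{SS} S. Sanford and N. Snyder, \emph{Invertible fusion categories}, arXiv:2407.02597.

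\bibitem[SVO06]{SVO} S. Skryabin and F. Van Oystaeyen, \emph{The Goldie theorem for $H$-module algebras}, J. Algebra \textbf{305} (2006).

\bibitem[Tot99]{Tot} B. Totaro, \emph{The Chow ring of a classifying space}, in Algebraic $K$-Theory, Proc. Sympos. Pure Math. \textbf{67}, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
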